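# On the total pants length of surfaces of large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed hyperbolic surface of genus $g$ has a pants decomposition of total length at most $g^{7/6+o(1)}$. This matches the lower bound of Guth, Parlier and Young, and determines the exponent both for the worst surface and for a Weil–Petersson random surface. The proof takes place on metric ribbon graphs. By cutting along multicurves, we find a prescribed ribbon graph inside a given one at a controlled cost. We use this to present almost all of a surface as two subsurfaces which are mirror images of each other.

## 1. Introduction

### 1.1 Overview

The *total pants length* $\operatorname{tpl}(X)$ of a closed surface $X$ of genus $g\ge2$ is the infimum of the total lengths of its pants decompositions. Guth, Parlier and Young [GPY11] proved by a volume count that a Weil–Petersson random hyperbolic surface satisfies $\operatorname{tpl}(X)\ge g^{7/6-\epsilon}$ with probability tending to one. In the other direction, the linear bounds on Bers' constant give $O(g^2)$. The correct exponent was left open, even for random surfaces. We show that it is $7/6$.

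Our main tool comes from the work of Andersen, Borot, Charbonnier, Giacchetto, Lewański and Wheeler [ABC+20]. They view a metric ribbon graph as a measured foliation. It can then be cut along any multicurve, the result is again a metric ribbon graph, and the cut is undone by gluing with a twist. They use this to integrate over moduli spaces. We use it to construct subsurfaces. A trivalent graph with $3m$ edges carries about $\lambda^{3m}$ multicurves with weights of order $\lambda$, and we turn almost all of this freedom into control over the combinatorics of a subsurface.

### 1.2 Context: short decompositions of surfaces

Linear bounds on Bers' constant are due to Buser and Seppälä [BS92], with an improved constant by Parlier [Par24]. Balacheff, Parlier and Sabourau [BPS12] obtained nearly linear bounds on the total pants length of punctured spheres and hyperelliptic surfaces. For surfaces made of $T$ triangles, Colin de Verdière, Hubard and de Mesmay [CHM15] obtained $O(g^{3/2}T^{1/2})$, which is quadratic when $T$ is of order $g$.

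Several devices below are adapted from other sources.

- The removal of handles in Lemma 2.5 follows the cut-and-paste of [LPVV01].
- Lemma 3.3 is a counting argument in the spirit of [GPY11].
- Proposition 3.4 combines Tunstall's stopping rule [Tun67] with the collision argument of the leftover hash lemma [ILL89], applied to a block source [CG88].
- The decomposition into clusters of small radius is Awerbuch's [Awe85].
- The doubled edges of Section 4 are the standard meridians of a thickened surface.

### 1.3 Detailed summary of results

**Short decompositions.** A *cut system* on a connected surface of genus $g$ is a family of $g$ disjoint simple closed curves with connected complement.

**Theorem A1.** *For every $\epsilon>0$ there is $C_\epsilon$ with the following property. A connected metric ribbon graph of genus $g\ge1$, with $f$ faces and total edge length $L$, has a cut system of length at most $C_\epsilon g^{1/6+\epsilon}L$. It has a pants decomposition of length at most $C_\epsilon g^{1/6+\epsilon}\log(2g+f)\,L$.*

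**Theorem A2.** *Let $X$ be a closed oriented surface of genus $g\ge2$.*

1. *If $X$ is hyperbolic, then $\operatorname{tpl}(X)\le C_\epsilon\, g^{7/6+\epsilon}$.*
2. *If $X$ is glued from $T$ unit equilateral triangles, then $\operatorname{tpl}(X)\le C_\epsilon\, g^{1/6+\epsilon}\,T$.*

The lower bounds of [GPY11] now give the following.

**Corollary A3.** *We have $\sup_{X\in\mathcal M_g}\operatorname{tpl}(X)=g^{7/6+o(1)}$. For a Weil–Petersson random surface, $\log\operatorname{tpl}(X)/\log g\to7/6$ in probability. For the random equilateral surfaces of [GPY11], $\log\operatorname{tpl}(X)/\log T\to7/6$ in probability.* ■

We do not determine the factor $g^{o(1)}$.

**Copying a ribbon graph.** For most of the proof we allow ourselves to attach tubes of length zero to the surface. A surface of genus at most $N$ receives *few* tubes, which implies at most $N/(\log N)^A$ for every fixed $A$ and large $N$. A *unicellular diagram* is a ribbon graph with one vertex, one face and edges of length one. We write $\mathsf g$ for the genus.

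**Theorem B1.** *Let $\epsilon>0$ and let $N$ be large. Let $Y,H$ be unicellular diagrams with $0<2\mathsf g(H)\le\mathsf g(Y)\le N$. After attaching few tubes to $Y$, one can draw $H$ in it with length at most $N^{1+t+\epsilon}$, where*
$$t=\frac13\log\frac{\mathsf g(Y)}{\mathsf g(Y)-\mathsf g(H)}.$$

**Mirror images.** We call a multicurve *planarising* if its complement has genus zero.

**Theorem B2.** *Let $\epsilon>0$ and let $N$ be large. After attaching few tubes, every unicellular diagram of genus $N$ has a planarising multicurve of length at most $N^{7/6+\epsilon}$.*

One can think of $t$ as a time. We consume parts of the surface during a time $1/3$, so that a piece removed at time $t$ is the mirror image of a piece removed elsewhere at time $1/3-t$. What remains at time $1/6$ then has a mirror image which is as short as itself.

Theorems B1 and B2 are proved in Sections 3 and 4. In Section 5 we replace the tubes by handles of the surface itself.

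**Notation for statements and proofs.** Proofs end with □. Quoted results and immediate consequences end with ■. "With high probability" means with probability $1-o(1)$ as $N\to\infty$.

## 2. Ribbon graphs with tubes

This section sets up lengths and a few operations on subsurfaces. It ends with a reduction from arbitrary ribbon graphs to random ones.

### 2.1 Walls and cutting

A ribbon graph $G$ may be disconnected and have any valencies. Its thickening $|G|$ is an oriented surface made of vertex discs and bands. The genus of a disconnected surface is the sum of the genera of its components. We call $G$ *unicellular* if it is connected and has one face.

Deleting an edge lowers the genus by at most one. Deleting an edge between two different faces merges them and preserves the genus. Hence every connected ribbon graph has a spanning unicellular subgraph of the same genus.

A *wall* is the co-core of a band. The *length* of a curve or graph in $|G|$ is its number of crossings with the walls, weighted by the edge lengths. This is the transverse measure of [ABC+20, §2.2.3]. A *multicurve* is any finite union of disjoint simple closed curves. A *drawing* of a ribbon graph in an oriented surface is an embedding which induces its cyclic orders.

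We use the cutting operation of [ABC+20, §2.4] in the following form.

**Lemma 2.1.** *Let $G$ have total edge length $L$, and let $Z\subset|G|$ be a multicurve or a drawn graph of length $\Lambda$. The complement of $Z$ retracts onto a drawn ribbon graph of length at most $L+\Lambda$.*

*Proof.* The crossings with $Z$ divide the walls into segments of total weight $L+\Lambda$. These segments divide the complement into regions. Take a spine of each region, and join the spines by one edge across each segment. □

### 2.2 Diagrams and stabilisations

A *diagram* with $m$ *chords* is a perfect matching of $2m$ linearly ordered *ends*, viewed as a one-vertex ribbon graph with unit edge lengths. A *uniform* diagram is a uniformly random such matching. A unicellular diagram $Y$ has $2\mathsf g(Y)$ chords, and it has unicellular subdiagrams of every smaller genus.

We write $Y\vee Z$ for concatenation and $\bar Y$ for the mirror image. If $Y$ is unicellular, $Y^*$ is its dual in the closed surface obtained by capping $|Y|$.

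In Sections 2–4 the integer $N$ tends to infinity, and all estimates are uniform in the diagrams. Unicellular diagrams in hypotheses have genus at most $N$. Put
$$D=\lceil\exp((\log\log N)^2)\rceil .$$
*Few* means at most $N(\log N)^{O(1)}/D$.

**Definition 2.2.** Let $Y$ be a disjoint union of diagrams. A *stabilisation* $Y^+$ is obtained from $|Y|$ by attaching oriented tubes along pairs of discs disjoint from the walls. Tubes carry no walls. A drawing in $Y^+$ has *stretch* $\sigma\ge1$ if its length is at most $\sigma N$. We write $Z\prec_\sigma Y$ if $Z$ has a drawing of stretch $\sigma$ in a stabilisation of $Y$ by few tubes.

Lemma 2.1 and its proof remain valid in $Y^+$. Each construction below adds $O(N\log N/D)$ tubes to those in its hypotheses. We use $(\log N)^{O(1)}$ constructions in all, so the tubes remain few.

A drawing is *near* a drawn graph $Z$ if it lies in a thin neighbourhood of $Z$ together with new tubes attached there. Drawings near disjoint graphs are disjoint. With one tube we can add an edge to a drawing, or reroute an edge, at length zero. In particular, $Z\vee Z'$ can be drawn near $Z\sqcup Z'$ at no extra length.

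### 2.3 Elementary operations

**Lemma 2.3 (Composition).** *If $Z$ is drawn with stretch $\sigma$ and $W\prec_{\sigma'}Z$, then $W$ can be drawn near $Z$ with stretch $D\sigma\sigma'$. The bound also applies to each component of $W$ separately.*

*Proof.* At most $N/D$ chords of $Z$ are longer than $D\sigma$. Reroute them through tubes, and then compose the embeddings. □

Consider disjoint oriented simple closed curves, called *rims*, and disjoint arcs which end on the right-hand sides of the rims and avoid them otherwise. Order the rims and choose a starting point on each. Reading the ends of the arcs along the rims defines a diagram.

**Lemma 2.4 (Rims).** *Suppose there are $r$ rims and $m$ arcs. The diagram they define can be drawn near their union using at most $2m/D+r$ tubes. Its length is at most the length of the arcs plus $D$ times the length of the rims.*

*Proof.* Divide the ends on each rim into consecutive blocks of $D$ ends, the last one possibly smaller. Slide the ends of each block along the rim to a common point. Each point of a rim is passed at most $D$ times. Join the common points, in order, to a central vertex by edges running through tubes, and contract these edges. □

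**Lemma 2.5.** *Let $Y$ be a unicellular diagram.*

1. *(Splitting.) If $g_1+\dots+g_s\le\mathsf g(Y)$ and $s\le D^2$, there are unicellular diagrams $Z_i$ of genus $g_i$ with $\bigsqcup Z_i\prec_{O(sD)}Y$.*
2. *(Complement.) If $Z\prec_\sigma Y$ is a unicellular diagram with $\mathsf g(Z)\le\mathsf g(Y)$, there is a unicellular diagram $W$ of genus $\mathsf g(Y)-\mathsf g(Z)$ with $Z\sqcup W\prec_{O(D\sigma)}Y$.*
3. *(Dual.) We have $Y^*\prec_{O(D)}Y$.*

*Proof.* In each case we apply Lemma 2.4.

(1) Choose nested unicellular subdiagrams $Y_0\subset\dots\subset Y_s$ with $\mathsf g(Y_i)=g_1+\dots+g_i$, and nested regular neighbourhoods of them. The rim for $Z_i$ is the boundary of the neighbourhood of $Y_{i-1}$. It has length at most $4N$. The arcs are the chords of $Y_i\setminus Y_{i-1}$. The resulting diagram is $|Y_i|$ with $|Y_{i-1}|$ replaced by a disc, so it is unicellular of genus $g_i$.

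(2) The complement of $Z$ is connected and has genus at least $\mathsf g(Y)-\mathsf g(Z)$. Take the spine given by Lemma 2.1. Use the boundary of a neighbourhood of a spanning tree as the rim, and the other edges as arcs. Keep a unicellular subdiagram of the required genus.

(3) Use the boundary of $|Y|$ as the rim, and arcs parallel to the walls. □

The next lemma reverses a decomposition.

**Lemma 2.6 (Reassembly).** *Let $s$ be bounded, and let $Y,Z_1,\dots,Z_s$ be unicellular diagrams with $\sum\mathsf g(Z_i)=\mathsf g(Y)$. Suppose the $Z_i$ are drawn disjointly, with stretches $\sigma_i$, in a stabilisation $Y^+$ by few tubes. Suppose they are also drawn disjointly in some $X^+$, with stretches $\sigma_i'$. Then $Y$ can be drawn near the second drawing with stretch $D^{O(1)}\sum\sigma_i\sigma_i'$.*

*Proof.* Let $u$ be the number of tubes of $Y^+$, and cap $Y^+$ to a closed surface $S$. Extending the walls to the centre of the cap draws $Y^*$ in $S$. This drawing crosses the chords of $Z_i$ at most $\sigma_iN$ times.

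Each $Z_i$ has one face, so $S$ is the connected sum of the capped surfaces $|Z_i|$ and a surface of genus $u$. Remove small discs around the vertices of the $Z_i$, and regard their chords as walls. The result is a stabilisation of $\bigsqcup Z_i^*$ by $u+s-1$ tubes. In it, $Y^*$ crosses the walls of $Z_i^*$ at most $\sigma_iN$ times.

By Lemmas 2.5(3) and 2.3, we can draw $Z_i^*$ near $Z_i\subset X^+$ with stretch $D^{O(1)}\sigma_i'$. After rerouting at most $N/D$ chords, each of its chords has length at most $D^{O(1)}\sigma_i'$. Composing the embeddings draws $Y^*$ with stretch $D^{O(1)}\sum\sigma_i\sigma'_i$. Finally, compose with $Y=Y^{**}\prec_{O(D)}Y^*$. □

### 2.4 Randomisation

Few tubes cannot make a whole diagram random. They can, however, make each of $D$ pieces random, if all the pieces share the same randomness.

**Proposition 2.7.** *Let $Y$ be a unicellular diagram. Let $m_1,\dots,m_s$ be positive even integers with $s\le\log N$ and $D\sum m_j\le2\mathsf g(Y)$. There are random diagrams $Z_{i,j}$, for $i\le D$ and $j\le s$, such that:*

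1. *for each $i$, the diagrams $Z_{i,1},\dots,Z_{i,s}$ are independent and uniform, with $m_1,\dots,m_s$ chords;*
2. *with high probability, $\bigsqcup Z_{i,j}\prec_{D^{O(1)}}Y$.*

*Proof.* For each $j$, split off $D$ unicellular diagrams with $m_j$ chords. We treat the values of $j$ independently. Fix one, write $m=m_j$, and call the diagrams $Y_1,\dots,Y_D$. In the vertex disc of $Y_i$, draw a small rim $c_i$ with the chords attached outside it. Their ends leave $2m$ gaps on $c_i$.

We construct $2m$ disjoint arcs, called *columns*. They start inside $c_1$, leave it through different gaps, and reach the corners of $|Y_1|$. They then slide along $\partial|Y_1|$ in blocks of $D$, and each block passes through a tube to the inside of $c_2$. They leave $c_2$ through different gaps, and so on up to $c_D$. The columns avoid the chords, use at most $2m+D$ tubes, and have total length $O(mD^2)$.

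Push all the rims back along each column by a finger move. Near the start of every column there is now a bundle of $D$ parallel, coherently oriented strands, in the order $c_1,\dots,c_D$. Cut these bundles. Choose a uniform permutation $\rho$ of the columns. Through a tube, join the incoming half of the bundle at column $a$ to the outgoing half at column $\rho(a)$. This joins strands of $c_i$ only to strands of $c_i$, and uses $2m$ tubes.

For each $i$, following the new rims defines a permutation of the ends of $Y_i$. It has the form $\varphi_i\rho\psi_i$ with fixed bijections $\varphi_i,\psi_i$, so it is uniform. Start each rim at its largest end, and order the rims by increasing largest end. By Foata's correspondence between permutations and words, this gives a uniform ordering of the ends, hence a uniform diagram $Z_{i,j}$.

The expected total number of rims, over all $i,j$, is $O(Ds\log N)$. It is therefore at most $\sqrt N$ with high probability. Lemmas 2.4 and 2.3 conclude the proof. □

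## 3. Copying a diagram

We first show that a uniform diagram contains large families of short diagrams. We then use such a family to realise prescribed chords. We need three known facts.

**(F1)** A graph with $v\ge2$ vertices and average degree at least $5/2$ has a cycle with $O(\log v)$ edges [AHL02]. ■

**(F2)** Take two sets of $v$ nodes, each node carrying three stubs, and join the stubs by a uniform bijection. For an absolute constant $\kappa>0$, the transition matrix from one side to the other has second singular value at most $1-\kappa$, with probability tending to one as $v\to\infty$. This follows from the expansion of random graphs [Pin73] and Cheeger's inequality; see [BDH22] for a sharp form. ■

**(F3)** If $f$ is the number of faces of a uniform diagram with $j$ chords and $y$ is a positive integer, then [HZ86]
$$\mathbb E\,y^f=\sum_{i\ge1}2^{i-1}\binom j{i-1}\binom yi\le3^j2^y. \qquad ■$$

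Fix a small $\epsilon>0$ and an even integer $\lambda\ge16$. For $N/D^3\le m\le N$, put
$$J=\lceil(\log\log N)^3\rceil,\qquad d=\lceil(\log\log N)^2\rceil,\qquad p=(\log N)^{-1/4},\qquad \ell=\lceil\sqrt{\log N}\rceil,$$
$$n=\lceil10\lambda pm\rceil,\qquad \Delta=2^{\ell+5}\lambda,\qquad \Theta=3m\log(\lambda/8).$$
In expressions $1-C\epsilon$, the constant $C$ is absolute. Other implied constants may depend on $\epsilon$ and $\lambda$.

### 3.1 Diagrams from multicurves

**Definition 3.1.** A *menu* is a set of at least $e^\Theta$ diagrams with $n$ chords, in which each of the $2n$ ends has at most $\Delta$ different partners altogether.

**Proposition 3.2.** *With high probability, a uniform diagram $Y$ with $m$ chords has the following property. There is a menu $\mathcal S_1$; for each $\alpha_1\in\mathcal S_1$ there is a menu $\mathcal S_2$; and so on up to $\mathcal S_J$. For every sequence of choices, $\alpha_1\sqcup\dots\sqcup\alpha_J$ can be drawn in $Y$ with $O(Jm/D)$ tubes and length $O(D(2\lambda+1)^Jm)$.*

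Replace the vertex of $Y$ by a small circle and label the $2m$ resulting vertices at random. This gives a trivalent ribbon graph $G_0$ drawn in $Y$. We regard labelled trivalent ribbon graphs as perfect matchings of $6m$ half-edges. The diagram and the labelling are determined by $G_0$ and one distinguished half-edge. Thus every labelled graph has probability at most
$$\frac{6m}{(2m-1)!!\,(2m)!}\le e^{O(m)}m^{-3m}. \tag{3.1}$$

Let $G$ be trivalent. Even edge weights $x_e\ge0$ satisfying the triangle inequalities at each vertex determine a multicurve $c_x$; see [ABC+20, §6.1]. Here we allow components parallel to the boundary. The multicurve divides the band $e$ into $x_e+1$ strips. It divides each vertex disc into a central hexagon and some rectangles.

Cutting along $c_x$ therefore leaves some annuli and a trivalent ribbon graph $G_x$ on the same labelled vertices. Its edges are the chains of strips and rectangles between hexagons.

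Put $\gamma=\lfloor\frac12\log_2m\rfloor$. We call $G_x$ a *child* of $G$ if all $x_e\le2\lambda$ and every component of $c_x$ traverses more than $\gamma$ edges.

**Lemma 3.3.** *With high probability, every descendant of $G_0$ of generation $0,\dots,J$ can be given girth greater than $\gamma$ by deleting at most $t=\lceil m/\sqrt{\log N}\rceil$ edges.*

*Proof.* A parent is recovered from its child by gluing. It suffices to know the numbers of cells in the chains and annuli, and one pair of identified sides for each component of $c_x$. This pair records the two boundary curves and the twist. There are $O(m)$ cells and $O(m/\gamma)$ components. Hence a graph has at most $e^{O(m)}$ parents.

Call a graph *bad* if $t$ edges can be deleted successively, each from a cycle of at most $\gamma$ edges in the current graph. We encode a bad graph by:

- the sets of initial and final half-edges of the deleted edges;
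- the matching of the other half-edges;
- for each initial half-edge, the sequence of turns along the rest of its cycle.

To decode, repeatedly choose a sequence of turns that can be followed along known edges, and restore the corresponding edge. This is always possible for the missing edge that was deleted last. The number of bad graphs is thus at most
$$3^{6m}(6m)^{3m-t}(2\sqrt m)^t\le e^{O(m)}m^{3m-t/2}.$$
By (3.1), a bad descendant exists with probability at most $e^{O(Jm)}m^{-t/2}=o(1)$. □

*Proof of Proposition 3.2.* Assume the conclusion of Lemma 3.3. We construct descendants $G_i$, with sets $B_i$ of *blocked* edges, such that $|B_i|=O(ipm)=o(m)$. The graph $G_i\setminus B_i$ will be disjoint from all rims and arcs constructed earlier. Initially $B_0=\varnothing$.

*The multicurves.* Enlarge $B_i$ by at most $t$ edges so that $K=G_i\setminus B_i$ has girth greater than $\gamma$. Prune the leaves of $K$, discard the components that become points or circles, and suppress bivalent vertices. By Euler characteristic, the resulting trivalent graph has at least $3(m-|B_i|)$ edges.

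Give each of these edges an arbitrary even weight in $[\lambda,2\lambda]$, and give weight zero to the rest of $G_i$. The triangle inequalities hold. We obtain at least $(\lambda/2)^{3m-o(m)}$ weight vectors $x$, and each defines a child.

*Cutting them into arcs.* Select each edge of $K$ independently with probability $p$. Removing the selected bands breaks $c_x$ into arcs and closed curves. Call a piece *long* if it has more than $\ell$ edges; all closed pieces are long.

An edge traversal lies on a long piece only if the $\lfloor\ell/2\rfloor$ edges before it, or those after it, are all unselected. These edges are distinct, by the girth bound. Since $p\ell\to\infty$, the long pieces have expected total length $o(m)$ in $G_i$. We can therefore fix a selected set $F$, with $|F|\le4pm$, for which this length is at most $m/2$ for at least half of the vectors $x$.

Enlarge $F$ by deleting edges between different faces until every component of $K\setminus F$ is unicellular. In a component with several faces, every face has more than $\gamma$ sides. Hence $|F|\le5pm$ afterwards.

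Call a component of $K\setminus F$ *small* if it has at most $D$ vertices. By (F1), it has average degree less than $5/2$. The small components therefore have at most $4|B_i\cup F|=o(m)$ vertices in total.

Discard the long pieces and the arcs in small components. For at least half of the vectors $x$, the discarded part has length at most $m$. Take as rims the boundaries of the other components; there are at most $2m/D$ of them. The remaining arcs define a diagram $\alpha(x)$ with at most $2\lambda|F|\le n$ chords.

*The menu.* Sort these vectors $x$ according to the edge weights of the discarded part, the restriction $x|_F$, and the set of endpoints of the retained arcs. There are at most $2^{4m+o(m)}$ classes. One class therefore contains at least $(\lambda/8)^{3m}$ vectors.

Within this class, the endpoints and their order are fixed. Since $2\ell\le\gamma$, a retained arc is determined by its endpoints. Hence $\alpha(x)$ determines $x$. Each endpoint has at most $\Delta$ possible partners, since a partner lies within distance $\ell$. After appending trivial chords to reach $n$ chords, these diagrams form a menu $\mathcal S_{i+1}$.

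*The next step.* Once $\alpha_{i+1}=\alpha(x)$ is chosen, put $G_{i+1}=(G_i)_x$. Block its edges which run through a band of $B_i\cup F$. There are at most $|B_i|+(2\lambda+1)|F|$ of them, because $x$ vanishes on $B_i$. After a slight shrinking, the unblocked part avoids the new rims and arcs.

The graph $G_i$ crosses each wall of $Y$ at most $(2\lambda+1)^i$ times. All rims and arcs together thus have length $O((2\lambda+1)^Jm)$ in $Y$. Lemma 2.4 concludes the proof. □

### 3.2 Prescribing the chords

Put $k=\lfloor(1-\epsilon)\Theta/\log N\rfloor$ and $k'=2\lfloor k/(2\epsilon)\rfloor$.

**Proposition 3.4.** *Let $\mathcal S$ be a menu. Let $R_0,\dots,R_d$ be uniform diagrams with $20n$ chords and let $H$ be a uniform diagram with $k'$ chords, all independent. As functions of these, one can choose $\alpha\in\mathcal S$ and a unicellular subdiagram $Z\subset H$ such that:*

1. *$Z$ can be drawn in $\alpha\sqcup R_0\sqcup\dots\sqcup R_d$ with $O(d)$ tubes, crossing each wall at most once;*
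2. *$Z$ has at most $k$ chords, and at least $(1-C\epsilon)k$ in expectation.*

*Proof.* **Step 1: a network.** A *box* consists of two discs joined by bands, which defines a permutation between the ends on the two discs. With high probability, at least $6n$ chords of each $R_i$ join the first half of its ends to the second half. Given their ends, these chords are matched uniformly. We may thus assume that $R_0$ contains a uniform box with $2n$ bands and that each other $R_i$ contains one with $6n$ bands.

Using tubes, connect the vertex of $\alpha$ and the boxes in series. Call the ends of $\alpha$ *terminals*. They lead by parallel strands to the bands of box $0$. On the far disc of that box, the ends $2i-1$ and $2i$ can be joined by a U-turn which obstructs no other end. This induces a uniform perfect matching $\pi$ of the terminals.

Group the ends of the other boxes in consecutive triples. These boxes then form a layered graph with $2n$ nodes per layer, whose first layer corresponds to the far ends of box $0$. Walks through distinct nodes can be drawn disjointly. Divide the last layer into $2k'$ nearly equal intervals, called *slots*, and identify the slots in order with the ends of $H$.

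Consider disjoint paths which alternate chords of $\alpha$ and pairs of $\pi$, and which begin and end with chords. Prolong their extremities by walks through the layers. If these walks are disjoint, finish in distinct slots, and join slots paired in $H$, then we have drawn a subdiagram of $H$. Its vertex is the last disc.

**Step 2: the paths.** Take $\alpha$ uniform in $\mathcal S$ and independent of the boxes. Explore the alternating cycles of $\alpha\cup\pi$ one chord at a time. When a cycle closes, restart at the least unexplored terminal.

Given $\pi$ and the exploration so far, $\alpha$ is uniform on the set $\mathcal S'$ of diagrams in $\mathcal S$ containing the revealed chords. The *cost* of a chord is the decrease of $\log|\mathcal S'|$ when it is revealed.

We divide the exploration into consecutive paths. A path ends as soon as its total cost reaches $\log n$, in which case it is *mature*. It also ends when it has $\lceil\log^2N\rceil$ chords or when its cycle closes. We stop after $k$ paths, or when fewer than $n/\log N$ chords remain at the start of a path.

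A chord has cost greater than $\log\Delta+y$ with conditional probability at most $e^{-y}$. The sum of the excesses over $\log\Delta$ thus has expectation at most $n=o(m)$. Apart from these excesses, $k$ paths cost at most
$$k(\log n+\log\Delta)\le(1-\epsilon)\Theta+o(m).$$
Stopping early requires a total cost of at least $\Theta-n\log\Delta/\log N=\Theta-o(m)$. So with high probability there are $k$ paths. The expected number of alternating cycles is $O(\log n)$. Hence the expected number of immature paths is at most $n/\log^2N+O(\log n)=o(k)$.

**Step 3: the endpoints are spread out.** Condition on the exploration before a given path. Let $\mu(v)$ be the probability, given also $\pi$, that this path is mature and ends at $v$. We claim that
$$\mathbb E\sum_v\mu(v)^2=O(\log^5N/n). \tag{3.2}$$

The left side is the probability that two independent samples $\alpha,\alpha'\in\mathcal S'$, with the same $\pi$, give mature paths with the same endpoint. By maturity, the two paths are mature and equal with probability at most $1/n$.

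If they differ, they part at a terminal where $\alpha$ and $\alpha'$ disagree. Fix $\alpha,\alpha'$ and expose $\pi$ along both paths simultaneously. Each exposure gives a terminal $y$ which is uniform among at least $n/\log N$ candidates. The paths can meet again only if, at some exposure, one of $y,\alpha(y),\alpha'(y)$ has already been visited by one of them. There are $O(\log^2N)$ exposures and visited terminals. This proves (3.2).

From both extremities of every path, run independent simple random walks forward through the layers. If the boxes satisfy (F2), the image of $\mu$ in the last layer differs in $\ell^1$ from the uniform measure of the same mass by at most
$$\sqrt{2n}\,(1-\kappa)^d\,\|\mu\|_2 .$$
By (3.2) and the choice of $d$, this has expectation $o(1)$. Since $n/k'\to\infty$, the same conclusion holds for the image on the slots.

**Step 4: coupling with $H$.** Let $a_w,b_w$ be the slots reached from the beginning and the end of path $w$. We construct $H$ along with the paths.

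First reveal $a_w$. If it is still unmatched in $H$, give it a partner $b_w'$ which is uniform among the other unmatched slots. Couple $b'_w$ optimally with $b_w$, conditionally on the boxes and on everything revealed so far. At the end, complete $H$ uniformly. Then $H$ is uniform and independent of the boxes, and the law of the paths and walks is unchanged.

At most $2k$ slots are matched during this procedure. By Steps 2 and 3, the expected number of $w$ for which $b_w'$ is defined and differs from $b_w$ is $O(\epsilon k)$.

The starting nodes of the walks are distinct and independent of boxes $1,\dots,d$. Two given walks therefore meet with probability $O(d/n)$, and finish in the same slot with probability $O(1/k')$. Since $kd=o(n)$, in expectation only $O(\epsilon k)$ walks meet another walk or share its slot.

Finally, if $a_w$ is already matched, then it is either the slot of another walk or some $b'_{w'}\neq b_{w'}$. So in expectation all but $O(\epsilon k)$ paths satisfy the conditions of Step 1, with an absolute implied constant. For given $R_0,\dots,R_d,H$, choose $\alpha$ so that the subdiagram obtained is as large as possible.

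**Step 5: faces.** Label the chords of $H$ at random. Any fixed set of labels then defines a uniform diagram. By (F3) with $y=k'$, some subdiagram has at least $\epsilon k$ faces with probability at most $12^{k'}(k')^{-\epsilon k}=o(1)$. Outside this event, deleting at most $\epsilon k$ chords makes our subdiagram unicellular. □

### 3.3 Proof of Theorem B1

Put $\theta=3J\log(\lambda/8)/\log N$.

**Lemma 3.5.** *Let $Y,H$ be unicellular diagrams with genera in $[N/D,N]$. There is a unicellular diagram $Z$, of genus at most $\mathsf g(H)$, such that*
$$Z\prec_{D^{O(1)}(2\lambda+1)^J}Y,\qquad Z\prec_{D^{O(1)}}H,\qquad \mathsf g(Z)\ge(1-C\epsilon)\min\{\theta\,\mathsf g(Y),\ \epsilon\,\mathsf g(H)\}.$$

*Proof.* Let $m$ be the largest even integer with
$$Dm\le2(1-\epsilon)\min\{\mathsf g(Y),\ \epsilon\,\mathsf g(H)/\theta\}.$$
Apply Proposition 2.7 to $Y$, asking in each of the $D$ groups for one diagram with $m$ chords and $J(d+1)$ diagrams with $20n$ chords. This is possible because $Jdn=o(m)$. Apply it independently to $H$, asking in each group for $J$ diagrams with $k'$ chords. This is possible because $Jk'\le\theta m/\epsilon$.

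In each group, apply Proposition 3.2 to the first diagram. Choose $\alpha_1,\dots,\alpha_J$ successively by Proposition 3.4, using fresh diagrams each time. These are independent of the current menu.

The subdiagrams obtained have at most $DJk$ chords in total, and at least $(1-C\epsilon)DJk$ in expectation. This needs no independence between the groups. Hence some outcome has at least $(1-C\epsilon-o(1))DJk$ chords and satisfies conclusion (2) of Proposition 2.7 for both $Y$ and $H$. Let $Z$ be the concatenation of its subdiagrams, and apply Lemma 2.3. □

*Proof of Theorem B1.* Start with $Y_0=Y$ and $H_0=H$. While $\mathsf g(H_i)>N/D$, apply Lemma 3.5 to $Y_i,H_i$ to obtain $Z_i$. Let $Y_{i+1}$ and $H_{i+1}$ be its complements, given by Lemma 2.5(2). The difference $\mathsf g(Y_i)-\mathsf g(H_i)$ stays constant.

Each round multiplies either $\mathsf g(Y_i)$ by at most $1-(1-C\epsilon)\theta$, or $\mathsf g(H_i)$ by at most $1-\epsilon/2$. The number of rounds is thus at most
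$$\frac{3t}{(1-C\epsilon)\theta}+O(\log D).$$
The last $H_i$ has few chords, so it can be drawn in $Y^+$ at length zero.

Let $Z$ be the concatenation of all the $Z_i$ and the last $H_i$. Then $\mathsf g(Z)=\mathsf g(H)$. Since $\log D=o(J)$ and $J\log D=o(\log N)$, composition gives
$$Z\prec_{N^{o(1)}}H,\qquad Z\prec_{N^{t'+o(1)}}Y,\qquad t'=\frac{t\,\log(2\lambda+1)}{(1-C\epsilon)\log(\lambda/8)}.$$
By Lemma 2.6, $H\prec_{N^{t'+o(1)}}Y$. Since $t\le\frac13\log2$, taking $\epsilon$ small and $\lambda$ large makes $t'-t$ arbitrarily small. □

## 4. Mirror images

**Lemma 4.1.** *Let a unicellular ribbon graph $G$ and its mirror image be drawn disjointly, with total length $\Lambda$. Join each vertex to its mirror image by a tube. The subsurface formed by the two thickenings and these tubes has a planarising multicurve of length at most $\Lambda$.*

*Proof.* Each edge and its mirror image close up through the tubes. The cyclic orders are opposite, so the resulting curves are disjoint. If $G$ has $e$ edges, the complement of these curves is connected, has Euler characteristic $-2e$, and has $2e+2$ boundary components. Its genus is therefore zero. □

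**Proposition 4.2.** *Let $\epsilon>0$, let $N$ be large, and let $Y$ be a unicellular diagram of genus $N$. There is a unicellular diagram $Z$ with $Z\sqcup\bar Z\prec_{N^{1/6+\epsilon}}Y$ and $2\mathsf g(Z)=N-O(N/D)$.*

*Proof.* Fix a large even integer $q$, and put
$$\tau=\frac13\log\frac q{q-1}+\frac1{q^2},\qquad \rho=\Big(1+\frac1{2q}\Big)^{-1},\qquad h_j=\Big\lfloor\frac{N(1-\rho)\rho^{j-1}}{q(q+1)}\Big\rfloor\quad(j\ge1).$$
Let $h_0=0$, and let $K$ be the first positive index with $h_K\le N/D$. Then $K=O(\log D)$, and $h_j\le h_{j-1}\le(1+1/q)h_j$ for $2\le j\le K$.

Split off from $Y$ unicellular diagrams $A_{j,0}$ of genus $q(q+1)(h_{j-1}+h_j)/2$, for $1\le j\le K$. Their total genus is at most $N$, and is $N-O(N/D)$.

For $j=1,\dots,K$ in turn, and for $i=0,\dots,q-1$, we construct unicellular diagrams with
$$E_{j,i}\sqcup W_{j,i}\sqcup A_{j,i+1}\prec_{N^\tau}A_{j,i},\qquad E_{j,i}=\overline{W_{j-1,q-1-i}},\qquad \mathsf g(W_{j,i})=(i+1)h_j. \tag{4.1}$$
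The genera are to add up at each step, and $E_{1,i}$ is empty. Thus $\mathsf g(E_{j,i})=(q-i)h_{j-1}$, and $A_{j,q}$ is empty. For $j\ge2$ we have
$$\mathsf g(A_{j,i})=\sum_{l=i}^{q-1}\big((q-l)h_{j-1}+(l+1)h_j\big)\ge(q-i)(q+1)h_j\ge q\,\mathsf g(E_{j,i}).$$
Theorem B1 therefore draws the prescribed diagram $E_{j,i}$ in $A_{j,i}$ with stretch $N^{\tau-1/(2q^2)}$. Taking its complement and splitting it gives (4.1).

Now stop halfway, and put $\Gamma_j=A_{j,q/2}$. Call $E_{j,i}$ and $W_{j,i}$ *early* if $i<q/2$, and *late* otherwise. The $\Gamma_j$ and all the early pieces are drawn disjointly in a stabilisation of $Y$. Up to factors $D^{O(1)}$, the stretch of $\Gamma_j$ is $N^{q\tau/2}$, and that of an early piece of index $i$ is $N^{(i+1)\tau}$.

Let $j<K$. The late pieces with first index $j$ account for the whole genus of $\Gamma_j$. Those of index $i$ have stretch $D^{O(1)}N^{(i+1-q/2)\tau}$ in $\Gamma_j$. Their mirror images are the early pieces
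$$\overline{E_{j,i}}=W_{j-1,q-1-i},\qquad \overline{W_{j,i}}=E_{j+1,q-1-i},$$
which have stretch $D^{O(1)}N^{(q-i)\tau}$ in $Y$. The product of the two stretches is $D^{O(1)}N^{(q/2+1)\tau}$, whatever $i$ is.

By Lemma 2.6, $\bar\Gamma_j$ can be drawn near these early pieces with stretch $D^{O(1)}N^{(q/2+1)\tau}$. No early piece is used twice, so all these drawings are disjoint from each other and from the $\Gamma_j$.

Take $Z=\Gamma_1\vee\dots\vee\Gamma_{K-1}$. The only unused diagrams are $\Gamma_K$ and the early pieces $W_{K-1,i}$ and $W_{K,i}$. Their total genus is $O(N/D)$. Finally, $(q/2+1)\tau\to1/6$ as $q\to\infty$. □

*Proof of Theorem B2.* Draw $Z\sqcup\bar Z$ in $Y^+$ by Proposition 4.2. Its complement is connected, and has genus $u\le N(\log N)^{O(1)}/D$. By Lemma 2.1, the complement contains a unicellular graph $G$ of genus $u$ and length $O(N^{7/6+\epsilon})$. After removing leaves and suppressing bivalent vertices, $G$ has at most $4u$ vertices; we omit it if $u=0$.

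Attach $u$ further tubes inside a small disc away from the walls and from these graphs, and draw $\bar G$ there at length zero. The complement of $Z\sqcup\bar Z\sqcup G\sqcup\bar G$ is now planar.

Apply Lemma 4.1 to both pairs, using at most $4u+1$ more tubes. The resulting curves, together with the boundaries of the four thickenings, form a planarising multicurve of length $O(N^{7/6+\epsilon})$. Since $\epsilon$ is arbitrary, the theorem follows. □

## 5. Removing the tubes

We first replace the tubes by few additional chords. We then draw these chords in a small set of genuine handles. In this section, drawings use no tubes unless stated.

### 5.1 From tubes to handles

**Lemma 5.1.** *Let $Y$ be a diagram. Suppose that a stabilisation by $u$ tubes has a planarising multicurve of length $\Lambda$. There is a diagram $U$ with at most $6u$ chords such that $Y\vee U$ has a planarising multicurve of length at most $2\Lambda$.*

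*Proof.* Discard the contractible curves. The vertex disc with its tubes is a surface $V$ of genus $u$ with one boundary component. All bands of $Y$ attach to an interval $I\subset\partial V$. The multicurve meets $V$ in $\Lambda$ arcs with endpoints in $I$, and in some closed curves.

Push the arcs parallel to $I$ into a disc neighbourhood of $I$. By Euler characteristic, the other arcs form at most $6u$ parallel classes relative to $I$. Each class lies in a band attached to the opposite side of that disc.

The disc, these bands and the bands of $Y$ form a subsurface $|Y\vee U|$. The curves lying in it have length at most $2\Lambda$. Their complement in it is a subsurface of a planar surface. □

A *handle* of a diagram is a pair of chords whose four ends are consecutive, in the order $abab$.

**Lemma 5.2.** *Let $X$ be a diagram with $2^{s+1}-1$ specified handles, where $s\ge1$, and let $Y$ be obtained by deleting them. Let $U$ have $u$ chords, with $C_0u\log(2u)\le2^s$ for a suitable absolute constant $C_0$. Then $Y\vee U$ can be drawn in $X$ with every chord of length $O(s^3)$.*

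*Proof.* Write a diagram as the word of its ends. If $h$ is a handle and $B,B'$ are blocks of consecutive ends, each of the following moves gives a diagram drawn in the previous one.

- *Sliding*, $hB\to Bh$: move $B$ along the boundary past $h$. Each end of $B$ crosses the walls of $h$ four times.
- *Exchange*, $BB'h\to B'B$: send $B'$ through the first band of $h$ and $B$ through the second. Each of these ends crosses one wall, and $h$ is used up.

We first gather $2^s$ handles at the end of the word. Regard the specified handles, in order, as the nodes of a complete binary tree, so that the odd-numbered ones are its leaves. Divide the word accordingly.

By induction, we bring the subword of each subtree to the form $SH$. Here $S$ consists of ends of $Y$ in their original order, and $H$ consists of the leaf handles. A leaf needs one slide. At an internal node, one slide and one exchange transform $S_1H_1hS_2H_2$ into $S_1S_2H_1H_2$. The handle $h$ has not been moved earlier. In the end, all chords have length $O(s)$.

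Now insert $u$ trivial chords of length zero just before the gathered handles. It remains to permute their $2u$ ends. An exchange swaps any two adjacent blocks which form a suffix of these ends.

Suppose a suffix of size $v$ is coloured with $0$ and $1$. To sort it by colour, sort its right half, exchange the halves, and sort the new right half. The pattern is now $0^a1^b0^c1^e$, and we exchange $1^b$ with $0^c1^e$. This takes $O(v)$ exchanges, and each end is involved in $O(\log v)$ of them.

To realise any permutation, first separate the ends destined for the two halves in this way. Then treat each half recursively, exchanging the halves to make each a suffix in turn. This takes $O(u\log(2u))$ exchanges, and each end is involved in $O(s^2)$ of them. Each exchange adds $O(s)$ to its length. □

### 5.2 Proof of Theorem A1

We use the following standard fact [Awe85]. In a graph with $e$ edges, one can delete at most $\delta e$ edges so that every component has radius $O(\delta^{-1}\log e)$. Indeed, grow a ball until the number of edges leaving it is at most $\delta$ times the number inside, remove it, and repeat. We call the components *clusters*.

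Let $P(g)$ be the least constant such that every metric ribbon graph of total length $L$, whose components have genus at most $g$, has a planarising multicurve of length at most $P(g)L$. Cutting along a simple nonseparating cycle gives $P(g)\le1+2P(g-1)$, so $P$ is finite.

Fix $\eta>0$ with $21\eta^{1/6}\le1/4$, and define $D$ using $N=g$. We claim that for large $g$,
$$P(g)\le21\,P(\eta g)+(\log g)^{O(1)}\Big(g^{1/6+\epsilon}+P(3g/\sqrt D)\Big). \tag{5.1}$$
It suffices to prove the bound for a connected graph of genus exactly $g$.

**Clusters.** Pass to a unicellular subgraph and make it trivalent, allowing edges of length zero. Rescale it to total length $g$, and subdivide its edges into pieces of length at most one. There are then at most $7g$ edges, and we count each as having length one. We must find a planarising multicurve of length at most $g$ times the right side of (5.1).

Delete at most $\eta g$ edges to obtain clusters of radius $O(\log g)$. Their total genus is at least $(1-\eta)g$. Cut along their boundaries, which have total length at most $14g$. By Lemma 2.1, the resulting spines have total length at most $21g$.

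The components of genus at most $\eta g$ account for the first term of (5.1). The remaining components are clusters, and there are at most $1/\eta$ of them. Let $G$ be one of them.

**A supply of handles.** Choose $M=2^{s+1}-1$ between $g/\sqrt D$ and $3g/\sqrt D$. Then $G$ contains $M$ vertex-disjoint unicellular subgraphs of genus one, each with $O(\log g)$ edges. We find them one at a time.

After deleting the vertices of those already found, the genus is still at least $\eta g/2$. Delete at most $\eta g/4$ more edges to form clusters of radius $O(\log g)$. One cluster has positive genus. Two interlaced fundamental cycles of its breadth-first tree give the next subgraph.

Cut around each of these subgraphs, and reattach it by a single edge to the boundary cycle left behind. This gives a connected graph drawn in $G$, with the same genus and radius $O(\log^2g)$. Contract a breadth-first tree. We obtain a diagram $X$ of genus $\mathsf g(G)$ with $M$ handles, all of whose chords have length $O(\log^2g)$ in $G$.

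**Using the handles.** Delete these handles from $X$, and take a unicellular subdiagram $Y$ of genus $\mathsf g(G)-M$, which is of order $g$. By Theorem B2 and Lemma 5.1, there is a diagram $U$ with at most $g(\log g)^{O(1)}/D$ chords such that $Y\vee U$ has a planarising multicurve of length at most $2g^{7/6+\epsilon}$.

By Lemma 5.2, $Y\vee U$ can be drawn in $G$ with chords of length $(\log g)^{O(1)}$. Cut along the image of the multicurve and along the boundary of $|Y\vee U|$. Inside $|Y\vee U|$, the result is planar. Outside, the genus is at most $M$, and Lemma 2.1 gives a spine of length $g(\log g)^{O(1)}$. This proves the bound in (5.1).

**The cut system.** The quantity $D$ exceeds every fixed power of $\log g$. Induction on the genus, using the bound just proved, therefore gives $P(g)=O(g^{1/6+2\epsilon})$.

The dual graph of a planarising multicurve has cycle rank $g$. The curves outside a spanning tree of this graph form a cut system. This proves the first assertion.

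**The pants decomposition.** Cutting along the cut system leaves a planar surface with $b=2g+f$ holes. It has a spine of length $L'=O(g^{1/6+2\epsilon}L)$. Join each hole to a spanning tree of the spine by an arc of length zero. Prune and resolve this tree so that its valencies are at most three and its leaves are the holes.

Split the tree recursively at an edge which leaves at most two thirds of the current holes on each side. For each subtree obtained, take the curve surrounding it and its holes. These curves are disjoint, and cut the surface into pairs of pants and annuli.

There are $O(\log b)$ levels. At each level, the curves follow the spanning tree at most twice and each hole at most once. They therefore have total length at most $4L'$. Discard parallel and peripheral curves, and add the cut system. □

### 5.3 Proof of Theorem A2

A closed hyperbolic surface of genus $g$ contains an embedded graph with $O(g)$ edges of bounded length, whose complementary components are discs and annuli. One can take the edges of Buser's decomposition into trigons [Bus92, §4.5].

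Apply Theorem A1 to each component of this graph; for planar components, use the last part of its proof. Add the boundary curves of a thin neighbourhood of the graph. The resulting multicurve has length $O(g^{7/6+\epsilon}\log g)$, and it cuts the surface into discs, annuli and pairs of pants. Discarding contractible and parallel curves leaves a pants decomposition. Since $\epsilon$ is arbitrary, this proves (1).

For (2), argue in the same way with a spanning unicellular subgraph of the one-skeleton. It has length at most $3T/2$, and its complement is a disc. □
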